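\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\E}{\mathbf E}
\newcommand{\kbar}{{\bar k}}
\newcommand{\kp}{k^{\mathrm{perf}}}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\val}{\operatorname{val}}

\title[The section conjecture for affine curves]{The section conjecture for affine curves over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

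\begin{document}
\parindent0cm
\parskip5pt

\begin{abstract}
Let $X$ be a smooth affine curve over a global field $k$ of characteristic $p$. We prove that every continuous section of the map from the \'etale fundamental group of $X$ to the absolute Galois group of $k$ is cuspidal or comes from a point of $X$ over the perfect closure of $k$. No hypothesis is made on the genus, on the points at infinity, or on the local behaviour of the section. The proof combines a degree computation, the distribution of the zeros of abelian $L$-functions, and Artin--Schreier theory.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth geometrically connected curve over a field $k$. Fix an algebraic closure $\kbar$ and put $G_k=\operatorname{Aut}(\kbar/k)$.

There are two geometric ways to split the surjection $\pi_1(X)\to G_k$. A rational point of $X$ gives a section, defined up to conjugation by $\pi_1(X_\kbar)$. A rational point at infinity gives sections with values in one of its decomposition groups; these are called \emph{cuspidal}, and Deligne's tangential base points are examples. Grothendieck~\cite{Gr} conjectured that there are no other sections if $X$ is hyperbolic and $k$ is finitely generated over $\Q$. The question also makes sense over a global field of characteristic $p$. One must then allow points over the perfect closure $\kp$, because purely inseparable extensions do not change $\pi_1$.

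The $p$-adic case is the best understood. Koenigsmann~\cite{Ko} treated the sections that lift to the Galois group of the function field. Stix~\cite{St} proved that a projective $p$-adic curve of positive genus with a section has index a power of $p$. Esnault and Wittenberg~\cite{EW} attached a cycle class to any section and recovered this fact from the algebraicity of its $\ell$-adic components. A recent preprint~\cite{OAI} proves the $p$-adic conjecture for projective curves, and deduces the conjecture over number fields for those curves whose rational points are known to be cut out by finite descent. Generic pointed curves in characteristic $0$ are treated in~\cite{LW}.

Over global function fields, much is known about adelic points. Harari and Voloch~\cite{HV} showed that Artin--Schreier descent cuts out the integral points of affine varieties; see~\cite{PV,CV} for projective curves. Such results apply to a section that is already known to come from a point at each place~\cite{HS}. The difficulty is that a section comes with no such points.

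In this paper we prove the following (Theorem~\ref{main}). \emph{If $k$ is a global field of characteristic $p$ and $X$ is affine, every section of $\pi_1(X)\to G_k$ is cuspidal or comes from a unique point of $X(\kp)$.} The curve need not be hyperbolic or non-isotrivial: the affine line is included. As far as we know, the conjecture had not been established for all affine hyperbolic curves over any global field. The theorem concerns the full \'etale fundamental group, and wild covers are essential to the proof. We do not settle the tame variant or the case of number fields. For projective curves we prove only that a section is geometric as soon as it lifts to one affine open subset (Corollary~\ref{proj}).

The plan is to evaluate regular functions at the section. A function $t$ on a cover of $X$ turns the section into a homomorphism from an open subgroup of $G_k$ to the fundamental group of a curve over a finite field. In \S\ref{sec2} we attach an $\ell$-adic degree to this homomorphism. We show that, for sufficiently many $t$, the degree becomes nonzero when a suitable scalar is added to $t$. The local input is a variant of the index theorem of~\cite{St,EW}.

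In \S\ref{sec3} we prove that a homomorphism of nonzero degree is induced, on Tate modules, by a morphism of curves followed by a profinite power of Frobenius. Related statements are known for isomorphisms~\cite{Ta}, and for homomorphisms of Galois groups under local hypotheses~\cite{ST}. Here we have no information on Frobenius elements at the outset, and we obtain it from a divisibility between $L$-functions. We use the Fej\'er kernel, as Drinfeld and Vl\u{a}du\c{t}~\cite{DV} did, together with the convolution formalism of Katz, Kr\"amer--Weissauer~\cite{KW} and Forey--Fres\'an--Kowalski~\cite{FFK}.

In \S\ref{sec4}, Artin--Schreier theory removes the power of Frobenius and shows that the resulting values of functions are the values at a point.

\medskip
{\it Notation.} From now on $k$ is the function field of a smooth projective geometrically connected curve $B$ over $\F_q$, of characteristic $p$. We write $\F$ for the algebraic closure of $\F_p$ in $\kbar$, and $\bar V=V_\F$ for a variety $V$ over a finite field. We fix a prime $\ell\neq p$ and put $\hat\Z'=\prod_{\ell'\ne p}\Z_{\ell'}$ and $\wp(u)=u^p-u$. Homomorphisms of profinite groups are continuous.

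\section{Degrees attached to a section}\label{sec2}

Let $Z$ be a smooth projective geometrically connected curve of genus at least $2$ over $\F_q$. Let $\Delta$ be the maximal prime-to-$p$ quotient of $\pi_1(\bar Z)$, and let $\pi_1'(Z)$ be the corresponding extension of $G_{\F_q}$ by $\Delta$.

\begin{lem}\label{unram}
Every homomorphism $\phi\colon G_k\to\pi_1'(Z)$ over $G_{\F_q}$ factors through $\pi_1(B)$.
\end{lem}

\begin{proof}
The image $C\subset\Delta$ of an inertia group at a place $v$ is procyclic, and a Frobenius element at $v$ acts on it by the power $q_v=q^{\deg v}$. Suppose that $C\ne1$. Choose an open subgroup $\Delta_1\subset\Delta$ which is normal in $\pi_1'(Z)$ and does not contain $C$. Then $C$ maps nontrivially to $(C\Delta_1)^{\rm ab}$, compatibly with Frobenius. This group is the prime-to-$p$ Tate module of a curve over $\F_{q_v}$. It is torsion-free and $q_v$ is not an eigenvalue of Frobenius on it, a contradiction.
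\end{proof}

We define $\deg\phi\in\Z_\ell$ to be the scalar given by
$$\Z_\ell=H^2(\bar Z,\Z_\ell(1))=H^2(\Delta,\Z_\ell(1))\xrightarrow{\ \phi^*\ }H^2(\bar B,\Z_\ell(1))=\Z_\ell .$$
Composing $\phi$ with a finite morphism of curves multiplies $\deg\phi$ by the degree of that morphism. Restricting $\phi$ to $G_{k'}$, for $k'/k$ finite separable, multiplies it by $[k'\F:k\F]$.

Let now $X$ be a smooth affine geometrically connected curve over $k$ and let $s$ be a section of $\pi_1(X)\to G_k$. A \emph{neighbourhood} of $s$ is the cover $Y\to X$ defined by an open subgroup containing $s(G_k)$. Put
$$A=\varinjlim_Y\sO(Y_\kbar).$$
This is the ring of the universal cover of $X_\kbar$. It is a domain over which every finite \'etale cover splits, and $G_k$ acts on it semilinearly, with open stabilisers. If $U$ is a connected variety over $\F_q$, an invariant point of $U(A)$ determines a homomorphism $G_k\to\pi_1(U)$, through the action of $G_k$ on its lifts to the finite \'etale covers of $U$.

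For each place $v$ of $k$, fix an embedding $\kbar\subset\overline{k_v}$ and an $\ell$-Sylow subgroup $S_v$ of $G_{k_v}\subset G_k$.

\begin{lem}\label{local}
Every neighbourhood $Y$ has a point in $Y(\overline{k_v})$ fixed by $S_v$.
\end{lem}

\begin{proof}
It suffices to find a closed point of $Y_{k_v}$ of degree prime to $\ell$. After a finite purely inseparable extension, $Y_{k_v}$ has a smooth compactification $C$. The curve $Y$ is a $K(\pi,1)$, and its cohomology with coefficients in $\mu_{\ell^n}$ is the same over $k_v$ as over the henselisation of $k$ at $v$. So $s$ yields compatible retractions
$$s^*\colon H^2(Y_{k_v},\mu_{\ell^n})\to H^2(k_v,\mu_{\ell^n})=\Z/\ell^n .$$
The resulting map $s^*c_1\colon\Pic(Y_{k_v})\to\Z_\ell$ is zero. Indeed, since $Y$ is affine, $\Pic^0(C)$ has finite cokernel in $\Pic(Y_{k_v})$; it also has finite index in the group of $k_v$-points of the Jacobian, which is virtually pro-$p$.

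By the Kummer sequence, an element $\beta$ of order $\ell$ in $\Br(k_v)$ therefore remains nonzero in $\Br(Y_{k_v})$, hence in $\Br(C)$. Lichtenbaum's duality (\cite{Li}, and \cite[\S9]{Sa} in characteristic $p$) says that a nonzero element of $\Br(C)$ is nonzero at some closed point. For $\beta$, such a point has degree prime to $\ell$. By the implicit function theorem we may move it into $Y_{k_v}$.
\end{proof}

Fix one place $v_0$, a point $y_Y\in Y(\overline{k_{v_0}})$ as in the lemma for each $Y$, and an ultrafilter on the directed set of neighbourhoods which contains all its final segments.

\begin{defn}
An element $t\in\operatorname{Frac}(A)$ is \emph{bounded} if there is a real number $C$ such that, for almost all $Y$ in the sense of the ultrafilter, $t$ is regular at $y_Y$ and $v_0(t(y_Y))\ge C$.
\end{defn}

The bounded elements form a valuation ring of $\operatorname{Frac}(A)$ containing $\kbar$.

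Let $Z_0$ be the smooth projective curve over $\F_p$ with affine equation $\wp(u)=x^\nu$, for a fixed $\nu\ge5$ prime to $p$. It has genus at least $2$. Any $t\in A$ is the $x$-coordinate of a point of $Z_0(A)$. This point is fixed by some $G_{k'}$ and so defines a homomorphism $\phi_t$ from $G_{k'}$ to $\pi_1'$ of $Z_0$ over the constant field of $k'$. We put
$$d(t)=\deg\phi_t/[k'\F:k\F]\in\Q_\ell ,$$
which does not depend on the choices. If $d(t)\ne0$, then $t\notin\F$.

\begin{prop}\label{nonzero}
Let $t\in A$ be bounded, let $k'/k$ be a finite Galois extension such that $G_{k'}$ fixes $t$, and let $v'$ be the place of $k'$ induced by $\kbar\subset\overline{k_{v_0}}$. Then $d(t+c)\neq0$ for every $c\in k'$ which is regular outside $v'$ and has a pole of sufficiently high order at $v'$.
\end{prop}

\begin{proof}
Since $S_{v_0}\cap G_{k'}$ is a Sylow subgroup of the decomposition group of $v'$, we may assume that $k'=k$. Let $c_1,c_2\in k$ be regular outside $v_0$, with poles of orders $n_1,n_2$ so large that $v_0(t(y_Y))>-n_i$ for almost all $Y$. It suffices to prove that
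\begin{equation}\label{diff}
p\,\bigl(d(t+c_1)-d(t+c_2)\bigr)=\pm(n_1-n_2)\deg v_0 ,
\end{equation}
for then $d(t+c)$ vanishes for at most one large pole order.

Choose $z_i\in Z_0(A)$ above $t+c_i$, both fixed by $G_{k''}$, and let $\bar B''$ be the curve with function field $k''\F$. Let $L$ be the complement of the zero section in the line bundle $x^*\sO(\infty)$, of degree $p$, on $\bar Z_0$. The pro-$\ell$ fundamental group of $L$ is the central extension of that of $\bar Z_0$ by $\Z_\ell(1)$ with class $\pm p$. The section $1$ of this line bundle lifts $z_i$ to $L(A)$, and hence lifts $\phi_{t+c_i}$, on $G_{k''\F}$, to this extension. By Lemma~\ref{unram}, the inertia group at a point $b\in\bar B''$ maps to $\Z_\ell(1)$, say by $m_{i,b}$ times the tame character. Modulo $\ell^n$, the lift trivialises the pulled-back class on a dense open subset of $\bar B''$, with residues $m_{i,b}$. The Gysin sequence gives
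\begin{equation}\label{gysin}
p\deg\phi_{t+c_i}\equiv\pm\sum_b m_{i,b}\pmod{\ell^n},
\end{equation}
almost all terms being zero modulo $\ell^n$.

Let $b$ lie over the place $v$ of $k$, and let $H$ be an $\ell$-Sylow subgroup of an inertia group at $b$. It lies in a conjugate of $S_v$. The class of $m_{i,b}$ modulo $\ell^n$ can be read from the action of $H$ on the fibre above $(z_i,1)$ of a single finite cover of $L$. This fibre is defined over $\sO(Y_\kbar)$ for $Y$ large. A conjugate $y$ of the point given by Lemma~\ref{local} is $H$-invariant, so it identifies this fibre, $H$-equivariantly, with the fibre above $(z_i(y),1)$.

The fixed field of $H$ in $\overline{k_v}$ is strictly henselian, and $b$ extends to a valuation on it with values in $\Z_{(\ell)}$. The point $(z_i(y),1)$ is an integral point of $L$ multiplied by a scalar of valuation $\max(0,-b(t(y)+c_i))$. Consequently
$$m_{i,b}\equiv\max\bigl(0,-b(t(y)+c_i)\bigr)\pmod{\ell^n}.$$
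If $v\neq v_0$, the right side is independent of $i$. If $v=v_0$, we take for $y$ a conjugate of a suitable $y_Y$, and it equals $-b(c_i)$. Now \eqref{gysin} gives \eqref{diff}.
\end{proof}

\section{Homomorphisms of nonzero degree}\label{sec3}

\subsection{Statement and reductions}
Let $Z$ and $\phi$ be as in Lemma~\ref{unram}. Let $J$ and $J_B$ be the Jacobians of $Z$ and $B$, and let $F$ denote the $q$-Frobenius endomorphism. Then $\phi$ induces a map $\phi_*$ from the prime-to-$p$ Tate module of $J_B$ to that of $J$, which commutes with $F$. On these modules $F^e$ makes sense for $e\in\hat\Z$.

\begin{thm}\label{hom}
Assume that $\deg\phi\ne0$. After replacing $k$ by a finite separable extension, and $\F_q$ by its constant field, there are a nonconstant morphism $f\colon B\to Z$ and an $e\in\hat\Z$ such that $\phi_*=F^ef_*$.
\end{thm}

The proof occupies the rest of this section. It is enough to treat an \'etale cover of $Z$ to which $\phi$ lifts. If $\phi$ lifts to a geometrically connected prime-to-$p$ cover $Z_1$, the lift has nonzero degree, so $H^1(\bar Z_1,\Q_\ell)$ injects into $H^1(\bar B,\Q_\ell)$ by Poincar\'e duality. The genus of $Z_1$ is thus bounded. Hence $\phi$ has open image, and we may assume it to be surjective.

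Let $g$ be the genus of $Z$. Put $r=2g-2$ and $r'=2g(B)-2$, and fix an integer $M\ge2$ with $r'<Mr$. We may assume that
\begin{equation}\label{gon}
\text{the gonality of $\bar Z$ exceeds $M^2+M$.}
\end{equation}
To see this, pull back $Z$ by multiplication by a large prime $\ell'$ on $J$, and replace $B$ by the induced \'etale cover. This preserves surjectivity and the ratio $r'/r$. Following an argument of Tamagawa~\cite[\S2]{Ta2}, suppose that the new curve carries a function of degree at most $\gamma=M^2+M$. Its conjugates generate a subfield of index at most $\gamma$. At most $\gamma$ conjugates suffice to generate it, so its genus is bounded in terms of $\gamma$. The group $(\Z/\ell')^{2g}$ acts faithfully on this subfield if $\ell'>\gamma$, which is impossible for large $\ell'$.

In particular $g\ge M^2+M$. Enlarging $\F_q$, we choose $b_0\in B(\F_q)$ and $z_0\in Z(\F_q)$, and we assume that $J(\F)[p]\subset J(\F_q)$. We embed $Z$ in $J$ by $z_0$ and write $W_a$ for the image of $\Sym^aZ$. For $a<g$, no nonzero translation preserves $W_a$, since none preserves the theta divisor $W_{g-1}$.

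\subsection{Convolution powers of the curve}
Identify $\bar\Q_\ell$ with $\mathbf C$ and let $Q=q^n$. Implied constants do not depend on $n$. A character $\chi$ of $J(\F_Q)$ defines a rank one local system $\sL_\chi$ on $J_{\F_Q}$. For $\chi\neq1$, let $\Theta_\chi$ be the conjugacy class in $\mathrm U(r)$ whose eigenvalues are those of Frobenius on $H^1(\bar Z,\sL_\chi)$, divided by $\sqrt Q$.

Perverse sheaves on $J$, modulo those of Euler characteristic zero, form a Tannakian category under convolution \cite{KW}, \cite[Ch.~3]{FFK}. Let $P$ be the perverse sheaf $\bar\Q_\ell(1/2)[1]$ on $Z\subset J$. It has Tannakian dimension $r$. As $Z$ is not hyperelliptic, a theorem of Katz \cite[Theorem~11.1]{FFK} says that its geometric Tannakian group contains $\mathrm{SL}_r$.

Let $\lambda=(\lambda_1\ge\dots\ge\lambda_r)$ be a dominant weight of $\mathrm{GL}_r$, with representation $V_\lambda$ and character $s_\lambda$, and put $|\lambda|=\sum\lambda_i$. By the above, $V_\lambda$ corresponds to a geometrically simple perverse sheaf $P_\lambda$ on $J$, pure of weight $0$. We write $\tau_\lambda$ for its trace function, $\Sigma_\lambda$ for its support, and $d_\lambda=\dim\Sigma_\lambda$. Geometrically, $P_\lambda$ is a direct summand of the pure complex
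$$C_{a,b}=P^{*a}*(P^\vee)^{*b},$$
where $a$ and $-b$ are the sums of the positive and of the negative entries of $\lambda$. For $\chi\ne1$, the K\"unneth formula shows that the cohomology of $C_{a,b}\otimes\sL_\chi$ lies in degree $0$. So $H^0(\bar J,-\otimes\sL_\chi)$ is a fibre functor on the category generated by $P$, and
\begin{equation}\label{fourier}
\sum_{x\in J(\F_Q)}\tau_\lambda(x)\chi(x)=s_\lambda(\Theta_\chi)\qquad(\chi\ne1).
\end{equation}
For $\chi=1$ the sum is $O(Q^{g/2})$. Purity and the support conditions for an intermediate extension~\cite{BBD} give closed subsets $\Sigma_{\lambda,i}$, with $\dim\Sigma_{\lambda,i}<i$, such that
\begin{equation}\label{stalk}
|\tau_\lambda|\ll Q^{-d_\lambda/2}\,\mathbf 1_{\Sigma_\lambda}+\sum_{0<i<d_\lambda}Q^{-i/2}\,\mathbf 1_{\Sigma_{\lambda,i}} .
\end{equation}
Note that $d_\lambda>0$ if $\dim V_\lambda>1$.

\begin{lem}\label{support}
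Let $|\lambda|=m$ with $1\le m<M$. If $d_\lambda\le m$, then $\Sigma_\lambda=W_m$.
\end{lem}

\begin{proof}
We first show that for any weight $\nu$ whose associated integers satisfy $a+b\le M^2$, one has
\begin{equation}\label{small}
\Sigma_\nu=W_a-W_b,\qquad d_\nu=a+b .
\end{equation}
A simple summand of $C_{a,b}$ with Euler characteristic zero would have vanishing cohomology after twisting by any $\chi\neq1$. Its trace functions would be constant, hence zero because $a+b<g$. So there are no such summands. By \eqref{gon}, the group $\mathfrak S_a\times\mathfrak S_b$ acts simply transitively on the general fibre of $Z^{a+b}\to W_a-W_b$. Every isotypic part of $C_{a,b}$ therefore has full support. If $\alpha$ and $\beta$ are the partitions formed by the positive and negative parts of $\nu$, this applies to $P_\alpha*P_\beta^\vee$. The constituents of $V_\alpha\otimes V_\beta^\vee$ other than $V_\nu$ have smaller $a$ and $b$, hence smaller support. This proves \eqref{small}.

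Now let $\lambda$ be as in the statement and put $j=m+1$. The constituents of $P_\lambda*P_\lambda^\vee$ are supported in $\Sigma_\lambda-\Sigma_\lambda$, of dimension less than $2j$. By \eqref{small}, the representation $V_\lambda\otimes V_\lambda^\vee$ contains neither of the representations with highest weights
$$(j,0,\dots,0,-j)\quad\text{and}\quad(1^j,0,\dots,0,(-1)^j),$$
where exponents denote repetition. Their characters are $|h_j|^2-|h_{j-1}|^2$ and $|e_j|^2-|e_{j-1}|^2$, where $h_j$ and $e_j$ are the characters of the symmetric and exterior powers.

By Pieri's rule, the multiplicity of the first is the coefficient of $x^j$ in $\prod_{i\ge2}(1+x+\dots+x^{\lambda_{i-1}-\lambda_i})$. Hence $\lambda_1-\lambda_r\le m$. Let $n_1\ge n_2\ge\cdots$ be the multiplicities of the distinct entries of $\lambda$. Then $n_1\ge r/(m+1)\ge j$, and Pieri's rule shows that the multiplicity of the second is the coefficient of $x^j$ in $\prod_{i\ge2}(1+x+\dots+x^{n_i})$. Hence $r-n_1\le m$.

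Thus all but at most $m$ entries of $\lambda$ are equal to one integer $c$, and the others differ from $c$ by at most $m$. As $|\lambda|=m$ and $r>m^2+m$, we have $c=0$. So \eqref{small} applies to $\lambda$ and gives $a+b\le m=a-b$. Therefore $b=0$ and $a=m$.
\end{proof}

\subsection{Images of Frobenius elements}
From now on $n$ tends to infinity through factorials. Let $n_p$ be the $p$-part of $n$, so that $n/n_p\to\infty$, and let $N$ be the $p$-primary part of $J(\F_Q)$. Since $F$ acts on $J(\F)[p^\infty]$ through a pro-$p$ group, $F^{n_p}$ fixes $N$. In particular $|N|=Q^{o(1)}$. We write $\E$ for the average over the nontrivial characters $\chi$ of $J(\F_Q)/N$.

For such a $\chi$, the local system $\phi^*\sL_\chi$ on $B_{\F_Q}$ has finite order and is geometrically nontrivial. Its first cohomology group defines a conjugacy class $\Theta'_\chi$ in $\mathrm U(r')$. The surjectivity of $\phi$ makes $H^1(\bar Z,\sL_\chi)\to H^1(\bar B,\phi^*\sL_\chi)$ injective. Hence
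\begin{equation}\label{incl}
\text{the eigenvalues of $\Theta'_\chi$ include those of $\Theta_\chi$, with multiplicity.}
\end{equation}

Let $\Gamma=\operatorname{Hom}_{\F_q}(J_B,J)$. By Tate's theorem~\cite{Tate}, $\phi_*\in\Gamma\otimes\hat\Z'$. Choose $h\in\Gamma$, depending on $n$, which is congruent to $\phi_*$ modulo the prime-to-$p$ part of $|J_B(\F_Q)|\cdot|J(\F_Q)|$. The image under $\phi$ of the Frobenius element at $b_0$ agrees, in $\pi_1'(J)$, with the Frobenius element at a point $a_0\in J(\F_q)$. Then $\phi^*\sL_\chi$ is the pullback of $\sL_\chi$ by $b\mapsto h(b-b_0)+a_0$: the two agree geometrically and at $b_0$.

Let $1\le m<M$. For $b\in B(\F_{Q^m})$ and $x\in J(\F_Q)$, put
$$D_b=\sum_{i=0}^{m-1}F^{ni}b,\qquad u(b)=h(D_b-mb_0)+ma_0,\qquad \mu(x)=\#\{b:u(b)\in x+N\}.$$
The trace formula reads $\sum_b\chi(u(b))=-Q^{m/2}\Tr\bigl((\Theta'_\chi)^m\bigr)$. As $m<g$, Parseval's identity gives
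\begin{equation}\label{L2}
\sum_{x\in J(\F_Q)}\mu(x)^2\ll|N|\,Q^m .
\end{equation}

\begin{prop}\label{dense}
There exist $m$ with $1\le m<M$ and $\delta>0$ such that, for infinitely many factorials $n$, at least $\delta Q^m$ points $b\in B(\F_{Q^m})$ satisfy $u(b)\in W_m(\F_Q)+N$.
\end{prop}

\begin{proof}
For $|\lambda|=m$, put $c_\lambda=\E\bigl[\Tr((\Theta'_\chi)^m)\,\overline{s_\lambda(\Theta_\chi)}\bigr]$. We claim that $c_\lambda$ fails to tend to zero for some $\lambda$ with $1\le|\lambda|<M$. Suppose the contrary.

If $|\lambda|=0$ and $\lambda\ne0$, then \eqref{fourier} and \eqref{stalk} give $\E\,s_\lambda(\Theta_\chi)=\sum_{x\in N}\tau_\lambda(x)+o(1)=o(1)$. So $\zeta\Theta_\chi$, with $\zeta$ uniformly distributed on the unit circle, becomes equidistributed among the conjugacy classes of $\mathrm U(r)$.

The Fej\'er kernel $K(x)=\sum_{|m|<M}(1-|m|/M)x^m$ is nonnegative on the unit circle, and $K(1)=M$. By \eqref{incl},
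$$\Tr K(\zeta\Theta'_\chi)\ge\Tr K(\zeta\Theta_\chi).$$
Multiply this by $w(\zeta\Theta_\chi)$, where $w=(r+\operatorname{Re}\Tr)^\kappa$ for a fixed integer $\kappa$, and average over $\zeta$ and $\chi$. On the left, the term of exponent $m>0$ is a fixed linear combination of the $c_\lambda$ with $|\lambda|=m$, and the term of exponent $-m$ is its conjugate. In the limit we find
$$r'\int_{\mathrm U(r)}w\ \ge\ \int_{\mathrm U(r)}w\cdot\Tr K .$$
As $\kappa\to\infty$, the weight $w$ concentrates at the identity. Hence $r'\ge Mr$, which is false. This proves the claim.

Fix such a $\lambda$, put $m=|\lambda|$, and pass to a subsequence along which $|c_\lambda|\gg1$. By \eqref{fourier} and Parseval's identity,
$$c_\lambda=-Q^{-m/2}\sum_{x\in J(\F_Q)}\mu(x)\overline{\tau_\lambda(x)}+o(1).$$
Insert \eqref{stalk}. By \eqref{L2} and the Cauchy--Schwarz inequality, each $\Sigma_{\lambda,i}$ contributes $O(|N|^{1/2}Q^{-1/2})$. The set $\Sigma_\lambda$ contributes $O(|N|Q^{(m-d_\lambda)/2})$. Therefore $d_\lambda\le m$. By Lemma~\ref{support}, we have $\Sigma_\lambda=W_m$, and so
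$$\sum_{x\in W_m(\F_Q)}\mu(x)\gg Q^m .$$
The intersections $W_m\cap(W_m+y)$, for $y\ne0$, have dimension less than $m$ and bounded degree. So only $O(|N|Q^{m-1})$ points of $W_m(\F_Q)$ are congruent modulo $N$ to another such point. By \eqref{L2} they contribute $o(Q^m)$. In the rest of the sum, each $b$ is counted at most once.
\end{proof}

\subsection{End of the proof of Theorem~\ref{hom}}
Take $m$, $\delta$ and $n$ as in Proposition~\ref{dense}. For each of the points $b$ that it provides, write
\begin{equation}\label{Eb}
h(D_b-mb_0)+ma_0=[E_b-mz_0]+y_b,\qquad y_b\in N,
\end{equation}
with $E_b$ effective of degree $m$. By \eqref{gon}, the divisor $E_b$ is determined by its class, so it is defined over $\F_Q$.

Give $\Gamma\otimes\mathbf R$ its Rosati norm, for which $\|F\rho\|^2=q\|\rho\|^2$. Consider the points $(F^n-1)^{-1}F^jh$ of the fixed torus $(\Gamma\otimes\mathbf R)/\Gamma$, where $j$ runs over the multiples of $n_p$ in $[0,n)$. Their number tends to infinity, so two of them are at distance $o(1)$. We obtain two such indices $j\ne j'$ and an element $\rho\in\Gamma$ with
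$$\rho\equiv(F^j-F^{j'})h \bmod (F^n-1)\Gamma,\qquad\|\rho\|^2=o(Q).$$
Since $F^j$ and $F^{j'}$ fix $y_b$, $a_0$ and $z_0$, equation \eqref{Eb} gives
\begin{equation}\label{rho}
\rho(D_b-mb_0)=[F^jE_b-F^{j'}E_b].
\end{equation}
We have $\rho\neq0$ for large $n$. Otherwise, by \eqref{gon}, every $E_b$ would be defined over one proper subfield of $\F_Q$. There would be $O(Q^{m/2})$ possible divisors $E_b$, hence by \eqref{L2} at most $Q^{3m/4+o(1)}$ points $b$.

Consider the morphism $\rho_m\colon\Sym^mB\to J$, $D\mapsto\rho(D-mb_0)$. We shall use the following remark.

\begin{itemize}
\item[$(*)$] If $W\subset J$ is a fixed closed subset which does not contain the image of $\rho_m$, then $\rho_m^{-1}(W)$ has $o(Q^m)$ points over $\F_Q$.
\end{itemize}

Indeed, $\rho_m^{-1}(W)$ lies in the pullback of a divisor from a fixed linear system. In a fixed projective embedding of $\Sym^mB$, this pullback has degree $O(\|\rho\|^2)$, so it has $O(\|\rho\|^2Q^{m-1})$ rational points.

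The map $b\mapsto D_b$ is at most $m$ to one. By \eqref{rho} and $(*)$, the image of $\rho_m$ is therefore contained in $W_m-W_m$ for large $n$.

Let $\eta$ be the generic point of $B$. It follows that $\rho(\eta-b_0)$ is the class of a nonzero divisor $E$ on $Z_\kbar$ whose positive part has some degree $\epsilon\le m$. Add the copies of $E$ attached to $m$ independent generic points of $B$. No cancellation occurs, because a point common to two copies is constant and has the same multiplicity in both. The sum thus has positive part of degree $m\epsilon\le m^2$. Its class lies in $W_m-W_m$, so \eqref{gon} forces $\epsilon=1$. Hence $E=f_1-f_2$ with $f_1\ne f_2$ in $Z(\kbar)$, not both constant. This expression is unique by \eqref{gon}, so $f_1,f_2\in Z(\kp)$. Such points define maps $B(\F)\to Z(\F)$, and
$$\rho_m(D)=[f_1(D)-f_2(D)].$$

For general $D$ the divisors $f_1(D)$ and $f_2(D)$ are disjoint, so $\rho_m(D)\notin W_{m-1}-W_{m-1}$. By $(*)$, the same holds for $D_b$, with $o(Q^m)$ exceptions. For these $b$, equation \eqref{rho} and \eqref{gon} give $F^jE_b=f_1(D_b)$ and $F^{j'}E_b=f_2(D_b)$. So there is a nonconstant $f\in Z(\kp)$ such that $E_b=f(D_b)$ for at least $\delta Q^m/2$ points $b$.

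By \eqref{Eb}, the homomorphism $h-f_*\colon J_B(\F_Q)\to J(\F_Q)/N$ is constant on the corresponding classes $D_b-mb_0$. If its image has order $\nu$, Weil's bound shows that each fibre accounts for at most $Q^m/\nu+O(Q^{m/2})$ points $b$. Hence $\nu$ is bounded, and divides an integer $\nu_0$ independent of $n$.

By the theorem of de Franchis--Severi~\cite{Sam}, $f=F^{a_n}f_0$ with $a_n\in\Z$ and with $f_0$ in a fixed finite set of nonconstant morphisms $B\to Z$. Along a subsequence, $f_0$ is fixed and $a_n$ converges to some $e\in\hat\Z$. Every point of $J_B(\F)$ lies in $J_B(\F_Q)$ for large $n$. So $\nu_0(\phi_*-F^ef_{0*})$ kills the prime-to-$p$ part of $J_B(\F)$. This group is divisible, whence $\phi_*=F^ef_{0*}$. \qed

\section{Algebraicity of sections}\label{sec4}

We return to $X$, $s$ and $A$. Here ``Frobenius'' means the map $a\mapsto a^p$. For $t\in A\setminus\F$, let $R_t$ be the union of the finite \'etale $\F[t]$-subalgebras of $A$. It is the ring of a universal cover of the affine line over $\F$.

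\begin{prop}\label{embed}
If $t\in A$ is fixed by $G_{k'}$ and $d(t)\ne0$, there is an injective $G_{k'}$-equivariant ring homomorphism $\iota\colon R_t\to\kbar$.
\end{prop}

We do not claim at this stage that $\iota$ is $\F$-linear.

\begin{proof}
Let $\F(Z)\subset\operatorname{Frac}(R_t)$ be a finite extension of the function field of $\bar Z_0$. Its inclusion in $\operatorname{Frac}(A)$ defines a homomorphism $\phi$ of nonzero degree from an open subgroup of $G_k$ to $\pi_1'(Z)$.

A field embedding $\F(Z)\to\kbar$, composed with a power of Frobenius, defines a morphism of schemes $\bar B'\to\bar Z$ for some cover $B'$ of $B$. It therefore induces a map of prime-to-$p$ abelianised fundamental groups. Call the embedding \emph{admissible} if this map is $\phi_*$ for $B'$ large. Admissible embeddings exist by Theorem~\ref{hom}, because $F^e$ acts on the Tate module in the same way as an element of $\operatorname{Gal}(\F/\F_q)$ acting on $\bar Z$.

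Two admissible embeddings differ by an integral power of Frobenius. To see this, normalise both to be $\F_q$-linear. They then correspond to pairs $(f,e)$ and $(f',e')$, where $f,f'\colon\bar B'\to\bar Z$ are $\F$-morphisms and $F^ef_*=F^{e'}f'_*$. The Weil pairings give $q^{e-e'}\deg f=\deg f'$ in $\hat\Z'$. Reduce modulo $q^n-1$, and represent $e-e'$ modulo $n$ by an integer $e_n$ with $|e_n|\le n/2$. For large $n$, the congruence forces the equality $q^{e_n}\deg f=\deg f'$ in $\Q$. So $e-e'\in\Z$, say $e\ge e'$. The maps $F^{e-e'}f$ and $f'$ then differ by a translation of $J$ which preserves $Z$. This translation is trivial, as required.

Admissibility is preserved by restriction to a smaller $\F(Z)$. After fixing the embedding on $\F(Z_0)$, we thus obtain a compatible system, hence an embedding $\iota$ of $R_t$. For $\sigma\in G_{k'}$, the embedding $\sigma\iota\sigma^{-1}$ is again admissible on every $\F(Z)$. So it is $\iota$ followed by an integral power of Frobenius. The two agree on $\F$, whose automorphism group is abelian, so this power is trivial.
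\end{proof}

Let $h\in\F[t]$ be fixed by a subgroup $H$ of $G_{k'}$, and let $u\in R_t$ satisfy $\wp(u)=h$. For $\sigma\in H$ we have $\sigma u-u\in\F_p$, so $u-\iota(u)$ is fixed by $H$. Hence
\begin{equation}\label{AS}
h-\iota(h)\in\wp(A^H).
\end{equation}

\begin{lem}\label{indep}
Let $L$ be the perfect closure of a finite extension of $k\F$, and let $f_1,\dots,f_n\in L$. Let $\alpha_1,\dots,\alpha_n$ be automorphisms of $\F$ which are distinct modulo integral powers of Frobenius. If $\sum_i\alpha_i(\zeta)f_i\in\wp(L)$ for all $\zeta\in\F$, then every $f_i$ lies in $\F$.
\end{lem}

\begin{proof}
Expand elements of $L$ at a place as series $\sum a_\nu\varpi^\nu$, with $\nu\in\Z[1/p]$. For $j>0$ prime to $p$, the finite sum $\sum_{e\in\Z}(a_{-jp^e})^{p^{-e}}$ vanishes on $\wp(L)$. Applying it to $\sum_i\alpha_i(\zeta)f_i$ gives a linear relation between the distinct automorphisms $\zeta\mapsto\alpha_i(\zeta)^{p^{-e}}$. All its coefficients vanish. So the $f_i$ have no poles.
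\end{proof}

\begin{defn}
An element $t\in A$ \emph{has the value} $a\in\kbar$ if there is a finite separable extension $k'/k$ such that $G_{k'}$ fixes $t$ and $a$, and
$$\zeta(t-a)\in\wp\bigl(A^{G_{k'(\zeta)}}\bigr)\qquad\text{for all }\zeta\in\F .$$
\end{defn}

The condition persists when $k'$ is enlarged. The value is unique. Indeed, the difference $a$ of two values lies in $\F$ by Lemma~\ref{indep}, hence in the constant field $\F'$ of $k'$. Then $a\F'\subset\wp(\F')$, so $a=0$. We write $\val(t)$ for the value. The map $\val$ is $\F$-linear and $G_k$-equivariant on its domain, and it is the identity on $\kbar$.

\begin{prop}\label{ring}
Every bounded element of $A$ has a value, and $\val$ is a homomorphism on the ring of these elements.
\end{prop}

\begin{proof}
Let $t$ be bounded. Choose $k'$ as in Proposition~\ref{nonzero}, with more than $p+2$ constants. Let $c,c'\in k'$ be as in that proposition, with different pole orders. Proposition~\ref{embed} gives embeddings $\iota$ and $\iota'$ for $t+c$ and $t+c'$. Let $\alpha,\alpha'$ be their restrictions to $\F$. After composing with powers of Frobenius, we may assume that any two of $\alpha$, $\alpha'$, $\mathrm{id}$ are equal or distinct modulo integral powers of Frobenius.

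Put $f=\iota(t+c)$ and $f'=\iota'(t+c')$. These are nonconstant elements of the perfect closure $L$ of $k'\F$. Apply \eqref{AS} to $\zeta(t+c)$ and $\zeta(t+c')$, with $H=G_{k'\F}$. Since $\kbar$ is algebraically closed in $A$, subtraction gives
$$\alpha(\zeta)f-\alpha'(\zeta)f'+\zeta(c'-c)\in\wp(L)\qquad(\zeta\in\F).$$
Suppose that $\alpha\ne\mathrm{id}$. By Lemma~\ref{indep}, $f$ is constant if $\alpha'\neq\alpha$, and $c'-c$ is constant if $\alpha'=\alpha$. Both are false, so $\iota$ is $\F$-linear. By \eqref{AS}, every $h\in\F[t+c]$ has the value $\iota(h)$. In particular $t$ has a value.

For bounded $t$, put $\beta(t)=\val(t^{p+1})-\val(t)^{p+1}$. We have just seen that $\beta(t+c)=0$. Now $\beta(t+\zeta c)$ is a polynomial in $\zeta\in\F$ of degree at most $p+1$, and it vanishes at all nonzero constants of $k'$. Hence $\beta(t)=0$.

For bounded $t_1,t_2$, the coefficient of $\zeta$ in $\beta(t_1+\zeta t_2)=0$ gives $\val(t_1^pt_2)=\val(t_1)^p\val(t_2)$. In particular $\val(t^p)=\val(t)^p$. Therefore
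$$\val(t_1t_2)^p=\val(t_1^pt_2^p)=\val(t_1)^p\val(t_2)^p ,$$
and $\val$ is multiplicative.
\end{proof}

For a neighbourhood $Y$, let $Y^c$ be the smooth compactification of $Y_\kbar$. The group $\pi_1(X)$ acts on the set $\widetilde X^c=\varprojlim_YY^c(\kbar)$ of points of the compactified universal cover. The stabilisers are the decomposition groups of the closed points of $X$ and of its points at infinity.

\begin{thm}\label{main}
Let $k$ be a global field of characteristic $p$, let $X$ be a smooth affine geometrically connected curve over $k$, and let $s$ be a section of $\pi_1(X)\to G_k$. Then $s(G_k)$ fixes exactly one point of $\widetilde X^c$. Consequently, either $s$ comes from a point of $X(\kp)$, or $s$ is cuspidal at a $\kp$-point at infinity. The two cases exclude each other, and the point is unique.
\end{thm}

\begin{proof}
The function $x+(x^2-x)^{-p}$ defines a finite \'etale map $\mathbf P^1\setminus\{0,1,\infty\}\to\mathbf A^1$. Pulling it back by a nonconstant function on $X$, we see that $Y_\kbar$ has at least three points at infinity for all large $Y$. We consider only such $Y$.

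Let $\xi_Y\in Y^c$ be the centre of the valuation ring of bounded elements. The curve $Y^+=Y_\kbar\cup\{\xi_Y\}$ is affine, and its regular functions are bounded elements of $A$. By Proposition~\ref{ring}, the map $\val$ on $\sO(Y^+)$ is evaluation at a point $x_Y\in Y^+(\kbar)$. These points are compatible, so they define $\tilde x\in\widetilde X^c$.

Let $\sigma\in G_k$. The curve $Y^+\cup\sigma Y^+$ is still affine. For a regular function $t$ on it,
$$t(\sigma x_Y)=\sigma\bigl(\val(\sigma^{-1}t)\bigr)=\val(t)=t(x_Y).$$
Hence $\sigma x_Y=x_Y$, and $\tilde x$ is fixed.

Let $\tilde x'=(x'_Y)$ be any fixed point, and let $t$ be regular on the affine curve $Y^+\cup\{x'_Y\}$. For $\zeta\in\F$, the solutions $u\in A$ of $\wp(u)=\zeta(t-t(x'_Y))$ are regular at $\tilde x'$, and exactly one of them vanishes there. That solution is fixed by every element of $G_k$ which fixes $t$ and $\zeta$. So $t(x'_Y)=\val(t)=t(x_Y)$. It follows that $\tilde x'=\tilde x$.

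The image of $\tilde x$ in the compactification of $X_\kbar$ is $G_k$-invariant, hence is a $\kp$-point, and $s(G_k)$ lies in one of its decomposition groups. If this point belongs to $X$, the decomposition group maps isomorphically onto $G_k$, and $s$ is the associated section. Otherwise $s$ is cuspidal. The last assertion follows from the uniqueness of $\tilde x$.
\end{proof}

\begin{cor}\label{proj}
Let $V$ be a smooth projective geometrically connected curve over $k$. A section $s$ of $\pi_1(V)\to G_k$ comes from a point of $V(\kp)$ if and only if it lifts to $\pi_1(X)$ for some dense affine open subset $X\subset V$. In that case, if $V$ has positive genus, the cycle class of $s$ on $V_{\kp}$ is the class of a point.
\end{cor}

\begin{proof}
The section of a point lifts to any open subset containing that point. Conversely, by Theorem~\ref{main}, a lift of $s$ has its image in a decomposition group of a point of $V(\kp)$, and so $s$ is the section of this point. The statement on cycle classes then follows from \cite[Theorem~2.6]{EW}.
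\end{proof}

\end{document}
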